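\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cond}[1]{\langle #1\rangle_y}
\newcommand{\opnorm}[1]{\|#1\|_{\mathrm{op}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}

\title{Sampling frustrated vector spins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
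We study the Gibbs measure of $n$ unit vectors in $\R^N$, $N\ge3$, on an arbitrary graph. Two coordinates of each vector interact ferromagnetically. The other $N-2$ interact through a potential which may be frustrated, involve many sites at once, and include fields of any sign. We assume the ferromagnetic couplings dominate the second derivatives of that potential. The law of the $N-2$ coordinates need not be log-concave. Nevertheless, we show it satisfies a sharp Poincar\'e inequality with constant $1/h$ at every temperature, where $h$ is the field along a ferromagnetic direction. This yields polynomial-time algorithms to sample the spins and approximate the partition function, also when $h=0$. If the domination is relaxed by any constant factor, approximation becomes NP-hard.
\end{abstract}

\section{Introduction}

Our subject is the Gibbs measure of $n$ interacting unit vectors in $\R^N$. We want to draw samples from it and to approximate its normalizing constant, in polynomial time, on any graph and at any temperature. Such measures include the Heisenberg ($N=3$) and $O(N)$ models of magnetism. They are also the positive-temperature versions of the low-rank relaxations used in synchronization. For ferromagnets, the task is solved when $N=1$~\cite{JS,RW} and $N=2$~\cite{Miao}. For $N\ge3$, the published guarantees we know of require either a high temperature or one that vanishes as $n$ grows. We remove this restriction, and we allow frustration in all but two coordinates.

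Let $N=k+2$ with $k\ge1$. Split each spin into a complex number and a \emph{transverse} part:
\[
x_p=(z_p,y_p)\in\C\times\R^k,\qquad |z_p|^2+|y_p|^2=1,\qquad p=1,\dots,n.
\]
Configurations form a product of spheres $\calM$, with uniform probability measure $dx$. The vector $y=(y_1,\dots,y_n)$ lies in $B^n$, where $B$ is the closed unit ball of $\R^k$. Given couplings $J_{pq}=J_{qp}\ge0$ with $J_{pp}=0$, fields $h_p\ge0$, and a real function $V$ which is $C^\infty$ near $B^n$, define
\begin{equation}\label{eq:H}
H(x)=\sum_{p<q}J_{pq}\Re(z_p\bar z_q)+\sum_p h_p\Re z_p+V(y).
\end{equation}
The inverse temperature is absorbed in these data. The objects of interest are
\begin{equation}\label{eq:P}\tag{P}
Z=\int_\calM e^{H}\,dx\qquad\text{and}\qquad \mu(dx)=\frac1Z e^{H(x)}\,dx.
\end{equation}
We make one assumption, called \emph{domination}, on the $k\times k$ blocks of the Hessian of $V$. For all $y\in B^n$ and $p\ne q$,
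\begin{equation}\label{eq:D}\tag{D}
\nabla^2_{pp}V(y)\preceq0\qquad\text{and}\qquad\opnorm{\nabla^2_{pq}V(y)}\le J_{pq}.
\end{equation}
This condition does not depend on the temperature, and it does not restrict the linear part of $V$.

Let $\nu$ be the law of $y$ under $\mu$, and write $\cond{\cdot}$ for conditional expectation given $y$. The moments
\[
m_p(y)=\cond{\bar z_p},\qquad M_{pq}(y)=\cond{\bar z_p\bar z_q}
\]
are real and nonnegative (Lemma~\ref{lem:currents}). Note that both factors in $M_{pq}$ are conjugated. Our analysis revolves around the symmetric matrix $S=S(y)$ with blocks
\begin{equation}\label{eq:S}
S_{pq}=\mathbf 1_{p=q}\Big(h_pm_p+\sum_lJ_{pl}M_{pl}\Big)I_k-M_{pq}\nabla^2_{pq}V.
\end{equation}

\begin{lemma}\label{lem:S}
Under~\eqref{eq:D}, $v^\top Sv\ge\sum_ph_pm_p|v_p|^2$ for all $v\in(\R^k)^n$ and $y\in B^n$.
\end{lemma}
\begin{proof}
The difference of the two sides is
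\[
\sum_{p<q}M_{pq}\Big(J_{pq}\big(|v_p|^2+|v_q|^2\big)-2v_p^\top(\nabla^2_{pq}V)v_q\Big)-\sum_pM_{pp}\,v_p^\top(\nabla^2_{pp}V)v_p.
\]
By~\eqref{eq:D} and $M_{pq}\ge0$, each term contributes a nonnegative amount.
\end{proof}

At zero temperature, the role of $S$ is familiar. Put $r_p=(1-|y_p|^2)^{1/2}$. For fixed $y$, the function $H$ is largest when $z_p=r_p$ for all $p$. The resulting function of $y$ has second derivative at most $-v^\top S_0v$ in the direction $(r_pv_p)_p$, where $S_0$ is~\eqref{eq:S} with $m_p=r_p$ and $M_{pq}=r_pr_q$. Hence it is concave, however rugged $V$ may be. For the isotropic ferromagnet at a critical point, $S_0$ is a rescaled form of the dual certificate which proves global optimality in synchronization~\cite{BBS,Boumal}.

This concavity is lost at positive temperature. Take $n=2$, $k=1$, $h=0$ and $V=Jy_1y_2$ with $J=J_{12}>0$. On the line $y_1=y_2=s$, the log-density of $\nu$ is $Js^2+\log I_0(J(1-s^2))$ up to a constant, with $I_j$ the modified Bessel functions. Its second derivative at $0$ is $2J(1-I_1(J)/I_0(J))>0$. The sign persists for small $h>0$.

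Our main result is that $\nu$ still satisfies a variance inequality of Brascamp--Lieb type~\cite{BL}, with $S$ in place of the Hessian. Write $m\nabla f$ for the vector with blocks $m_p\nabla_pf$.

\begin{theorem}\label{thm:poincare}
If~\eqref{eq:D} holds and all $h_p$ are positive, then every smooth function $f$ on $B^n$ satisfies
\begin{equation}\label{eq:BL}
\Var_\nu f\ \le\ \E_\nu\big[(m\nabla f)^\top S^{-1}(m\nabla f)\big]\ \le\ \E_\nu\sum_p\frac{m_p}{h_p}|\nabla_pf|^2.
\end{equation}
In particular, $\Var_\nu f\le h^{-1}\E_\nu|\nabla f|^2$ with $h=\min_ph_p$.
\end{theorem}

The constant $1/h$ does not depend on $n$, $N$, $J$ or $V$. Both inequalities in~\eqref{eq:BL} are attained by the isotropic ferromagnet, on every graph (Remark~\ref{rem:sharp}). If some fields vanish, the Poincar\'e constant is still at most $e^2n$: adding $1/n$ to each field changes $H$ by a function of oscillation at most $2$.

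One consequence is that dominated frustration cannot break replica symmetry in the transverse coordinates when $h>0$. Indeed, Poincar\'e inequalities tensorize, so the overlap $y\cdot y'/n$ of two independent samples has variance at most $2/(hn)$.

The second theorem solves~\eqref{eq:P}. Let $\Lambda\ge1$ be a known upper bound on
\[
\sum_{p<q}J_{pq}+\sum_ph_p+\max_{B^n}|V|+\max_{B^n}|\nabla V|.
\]
For counting, we assume $J$ and $h$ are rational and $V$ can be evaluated to accuracy $\xi$ in time polynomial in the input size and $1/\xi$. For sampling, whose output is continuous, we allow real arithmetic and real random variables, and work in the computational model of~\cite{Miao}.

\begin{theorem}\label{thm:algo}
Assume~\eqref{eq:D}, with any $h_p\ge0$, and let $\varepsilon\in(0,1)$. In time polynomial in $n$, $N$, $\Lambda$, $1/\varepsilon$ and the input size, randomized algorithms can
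\begin{enumerate}
\item[(a)] approximate $Z$ to relative error $\varepsilon$, with probability at least $3/4$;
\item[(b)] sample a configuration whose law is within total variation $\varepsilon$ of $\mu$.
\end{enumerate}
\end{theorem}

Thus there is a fully polynomial randomized approximation scheme (FPRAS) whenever the energy scale $\Lambda$ is polynomially bounded. The constant in~\eqref{eq:D} is exactly the threshold for this.

\begin{theorem}\label{thm:hard}
Fix $N\ge3$ and a rational $\lambda>0$. Replace $J_{pq}$ by $(1+\lambda)J_{pq}$ in~\eqref{eq:D}. Then approximating $Z$ within a factor of $2$ is NP-hard, even for quadratic $V$, zero fields and polynomially bounded $\Lambda$.
\end{theorem}

The following models are covered.

\begin{lemma}\label{lem:examples}
Condition~\eqref{eq:D} holds in each of these cases.
\begin{enumerate}
\item[(a)] $V=\sum_{p<q}y_p^\top A_{pq}y_q+\sum_p(w_p\cdot y_p-y_p^\top C_py_p)$, with $\opnorm{A_{pq}}\le J_{pq}$, $C_p\succeq0$ and arbitrary $w_p\in\R^k$.
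\item[(b)] $V=\sum_UW_U$, where $U$ ranges over sets of sites, $W_U$ is multilinear in $(y_p)_{p\in U}$, and $J_{pq}\ge\sum_{U\ni p,q}\max_{B^n}|W_U|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is immediate. In (b), the diagonal blocks vanish. For unit vectors $v_p,v_q$ with $p,q\in U$, the number $v_p^\top(\nabla^2_{pq}W_U)v_q$ is a value of $W_U$ on $B^n$.
\end{proof}

Case (a) includes couplings of random sign, arbitrary rotations along the edges, and random transverse fields. Case (b) includes $p$-spin glasses. The Heisenberg and $O(N)$ ferromagnets are the special case $A_{pq}=J_{pq}I_k$, $w=0$, $C=0$.

\subsection*{Related work}

Jerrum and Sinclair~\cite{JS} gave an FPRAS for the ferromagnetic Ising model, and Randall and Wilson~\cite{RW} a sampler. Miao~\cite[Thm.\,A.1]{Miao} recently did both for the ferromagnetic planar rotor (XY) model, by reduction to the permanent. That is the closest algorithmic result, and we use it as a subroutine. It corresponds to $k=0$ in~\eqref{eq:H}, where there is no transverse part to carry frustration.

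For general $N$, Bauerschmidt and Bodineau~\cite{BB} prove a log-Sobolev inequality when the spectrum of the coupling matrix has width less than $N$. Leake and Li~\cite{LL} prove a spectral gap when the matrix of absolute couplings has norm less than $N$. These results allow frustration in all coordinates, but only at high temperature. At the other extreme, Li and Erdogdu~\cite{LE} and Capel et al.~\cite{Capel} obtain rapid mixing from the absence of spurious local optima, at inverse temperatures that grow with the dimension. Theorems~\ref{thm:poincare} and~\ref{thm:algo} hold in both ranges and everywhere between them.

Conditions like~\eqref{eq:D} are known from Lee--Yang theory~\cite{DN,LS}. Liu~\cite{Liu} proved the Lee--Yang theorem for every $N$. Sun~\cite{Sun} proved it for diagonal pair couplings with one dominating ferromagnetic axis. Those papers locate zeros and do not give algorithms. Our condition asks for two ferromagnetic axes, but $V$ need not be quadratic. For quantum Hamiltonians of Lee--Yang type, a gap above the ground state proportional to the field is shown in~\cite{BGLW,RT}.

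In low-rank optimization, a direction in which the current point has no component turns second-order conditions into a positive semidefinite certificate~\cite{JBAS}. The matrix~\eqref{eq:S} is modeled on the certificate of Bandeira, Boumal and Singer~\cite{BBS} and Boumal~\cite{Boumal}. At positive temperature no direction is unused, and we compensate by rotating through a complex angle.

The tools have precedents too. Complex rotations and local Ward identities for spin systems go back to~\cite{MS,AS}. Our rotations are the spherical analogs of translations in the horospherical coordinates of Spencer and Zirnbauer~\cite{SZ}. Bochner identities are combined with inequalities of Alexandrov--Fenchel type by Shenfeld and van Handel~\cite{SvH} in convex geometry, and with log-concavity by Chen and Liu~\cite{CL} for matroids. The grid walk and annealing in Section~\ref{sec:algo} follow the standard pattern of~\cite{AK,JS}.

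\subsection*{Notation}

Sites are $p,q,l$. Transverse coordinates are indexed by pairs $i=(p,\alpha)$ and $j=(q,\alpha')$ with $\alpha,\alpha'\in\{1,\dots,k\}$, and $\partial_i=\partial/\partial y_{p\alpha}$. The imaginary unit is $\ii$. We write $|\cdot|$, $|\cdot|_\infty$ and $\|\cdot\|_{\mathrm F}$ for the Euclidean, maximum and Frobenius norms. The symbol $e^{\pm s}$ stands for a factor in $[e^{-s},e^s]$.

\section{The planar rotor model}\label{sec:xy}

Write $z_p=r_pe^{\ii\theta_p}$. Under $dx$, the vector $y$ is uniform on $B^n$, and the phases are uniform and independent of it. So, given $y$, the phases form a ferromagnetic rotor model.

To absorb the field, add a site $0$. For a complex matrix $\kappa$ indexed by $\{0,\dots,n\}$, with zero diagonal, let
\begin{equation}\label{eq:F}
F(\kappa)=\int\exp\Big(\sum_{p\ne q}\kappa_{pq}e^{\ii(\theta_p-\theta_q)}\Big)\prod_{p=0}^n\frac{d\theta_p}{2\pi}
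=\sum_\omega\prod_{p\ne q}\frac{\kappa_{pq}^{\omega_{pq}}}{\omega_{pq}!}.
\end{equation}
The sum comes from expanding the exponential. It runs over \emph{currents}: arrays of integers $\omega_{pq}\ge0$, $p\neq q$, with $\sum_q\omega_{pq}=\sum_q\omega_{qp}$ for all $p$. Call this common value $\omega_p$.

Define the symmetric matrix $\kappa(y)$ by $\kappa_{pq}=J_{pq}r_pr_q/2$ and $\kappa_{0p}=h_pr_p/2$ for $p,q\ge1$. By rotation invariance we may fix $\theta_0=0$ in~\eqref{eq:F}. Hence the density of $\nu$ is proportional to
\[
\rho(y)=e^{V(y)}F(\kappa(y)),
\]
and $Z$ is the average of $\rho$ over $B^n$.

\begin{lemma}\label{lem:currents}
The following hold.
\begin{enumerate}
\item[(a)] $0\le m_p\le1$ and $M_{pq}\ge0$.
\item[(b)] $\rho$ is smooth and positive on $B^n$. If $h_p>0$, then $m_p=r_p^2\gamma_p$ with $\gamma_p$ smooth and positive on $B^n$.
\item[(c)] $|\nabla_p\log F(\kappa(y))|\le\frac12\big(h_p+\sum_qJ_{pq}\big)^2$.
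\end{enumerate}
\end{lemma}
\begin{proof}
At $\kappa=\kappa(y)$ we have
\begin{equation}\label{eq:moments}
m_p=\frac{r_p}{F}\frac{\partial F}{\partial\kappa_{0p}},\qquad
M_{pq}=\frac{r_pr_q}{F}\frac{\partial^2F}{\partial\kappa_{0p}\,\partial\kappa_{0q}}.
\end{equation}
The series~\eqref{eq:F} has nonnegative coefficients and $|z_p|\le1$, which gives (a).

In both $F$ and $Fm_p$, the term of a current $\omega$ is a nonnegative constant times $\prod_{q\ge1}r_q^{2\omega_q}$. In $Fm_p$, only currents with $\omega_p\ge1$ contribute. Thus $F$ and $Fm_p/r_p^2$ are everywhere convergent power series in the variables $r_q^2=1-|y_q|^2$, with nonnegative coefficients. Their constant terms are $1$ and $h_p/2$. This gives (b).

For (c), integrate over $\theta_p$ first. With $\varphi=h_p+\sum_qJ_{pq}z_q$, this produces the factor $\sum_{b\ge0}(r_p^2|\varphi|^2/4)^b/b!^2$. Its logarithmic derivative in $r_p^2$ lies in $[0,|\varphi|^2/4]$. Conclude with $|\nabla_pr_p^2|\le2$.
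\end{proof}

Next, we express $F$ as a limit of permanents (compare~\cite[App.\,A]{Miao}). For an integer $\ell\ge2$, let $P_\ell(\kappa)$ be the matrix made of $(n+1)\times(n+1)$ blocks of size $\ell\times\ell$. Diagonal blocks are filled with ones, and block $(p,q)$ is filled with $\kappa_{pq}/\ell$. Put $F_\ell(\kappa)=\per P_\ell(\kappa)/\ell!^{\,n+1}$.

\begin{lemma}\label{lem:permanent}
As $\ell\to\infty$, $F_\ell\to F$ locally uniformly. If $\kappa$ is symmetric and nonnegative, with sum of entries $K$, then
\[
\Big(1-\frac{K^2}{2\ell}\Big)F(\kappa)\le F_\ell(\kappa)\le F(\kappa).
\]
\end{lemma}
\begin{proof}
For a permutation, let $\omega_{pq}$ count the rows of block $p$ sent to columns of block $q\ne p$. Then $\omega$ is a current with all $\omega_p\le\ell$. The number of permutations giving this current is $\prod_p\frac{\ell!^2}{(\ell-\omega_p)!}\big/\prod_{p\ne q}\omega_{pq}!$. Therefore,
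\[
F_\ell(\kappa)=\sum_\omega\chi_\ell(\omega)\prod_{p\ne q}\frac{\kappa_{pq}^{\omega_{pq}}}{\omega_{pq}!},\qquad
\chi_\ell(\omega)=\prod_p\prod_{b=0}^{\omega_p-1}\Big(1-\frac b\ell\Big),
\]
where $\chi_\ell(\omega)=0$ if some $\omega_p>\ell$. With $|\omega|=\sum_p\omega_p$, we have
\[
0\le\chi_\ell(\omega)\le1,\qquad 1-\chi_\ell(\omega)\le\frac{|\omega|(|\omega|-1)}{2\ell}.
\]
Dominated convergence gives the first claim. For the second, weighting the series~\eqref{eq:F} by $|\omega|(|\omega|-1)$ yields $\frac{d^2}{ds^2}F(s\kappa)$ at $s=1$. This is at most $K^2F(\kappa)$, because the exponent in~\eqref{eq:F} is real and bounded by $K$ in absolute value.
\end{proof}

We now use Alexandrov's inequality for permanents~\cite{vL}. It says that if $v,c\in\R^D$, if $v$ is nonnegative, and if $R$ is a list of $D-2$ nonnegative rows in $\R^D$, then
\begin{equation}\label{eq:AF}
\per(v,v,R)\,\per(c,c,R)\le\per(v,c,R)^2.
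\end{equation}

\begin{lemma}\label{lem:lorentz}
For all $y\in B^n$ and $c\in\R^n$,
\[
\Big\langle\Big(\sum_pc_p\bar z_p\Big)^2\Big\rangle_y\le\Big\langle\sum_pc_p\bar z_p\Big\rangle_y^2.
\]
\end{lemma}
\begin{proof}
Obtain $\kappa^s$ from $\kappa(y)$ by adding $sc_pr_p$ to each entry $\kappa_{0p}$, leaving $\kappa_{p0}$ unchanged. Let $g(s)=F(\kappa^s)$ and $g_\ell(s)=F_\ell(\kappa^s)$. By~\eqref{eq:moments}, the claim is that $g(0)g''(0)\le g'(0)^2$.

The $\ell$ rows of block $0$ in $P_\ell(\kappa^s)$ all equal $v+s\tilde c$, with $v$ nonnegative and $\tilde c$ real. The other rows are nonnegative and do not depend on $s$. Let $R$ consist of those rows and $\ell-2$ copies of $v$. Up to the common factor $\ell!^{\,n+1}$, the numbers $g_\ell(0)$, $g_\ell'(0)$ and $g_\ell''(0)$ are
\[
\per(v,v,R),\qquad\ell\per(v,\tilde c,R),\qquad\ell(\ell-1)\per(\tilde c,\tilde c,R).
\]
By~\eqref{eq:AF}, $g_\ell(0)g_\ell''(0)\le g_\ell'(0)^2$. The entire functions $g_\ell$ converge locally uniformly to $g$, so their derivatives converge too.
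\end{proof}

In real terms, Lemma~\ref{lem:lorentz} says that rotors fluctuate less along the field than across it. It can also be deduced from the Lee--Yang theorem for rotors~\cite{DN,LS}.

\section{The complex second variation}\label{sec:bochner}

We now vary the spins along the complex vector fields
\[
L_i=\bar z_p\frac{\partial}{\partial y_{p\alpha}}-2y_{p\alpha}\frac{\partial}{\partial z_p},\qquad i=(p,\alpha),
\]
where $\partial/\partial z_p$ is the Wirtinger derivative. With $z_p=s_p+\ii t_p$, we have $L_i=X_i^1-\ii X_i^2$ for
\begin{equation}\label{eq:X}
X_i^1=s_p\partial_i-y_{p\alpha}\frac{\partial}{\partial s_p},\qquad X_i^2=t_p\partial_i-y_{p\alpha}\frac{\partial}{\partial t_p}.
\end{equation}
These generate rotations of the $p$th sphere. Hence $\int L_iG\,dx=0$ for every smooth $G$ on $\calM$. Applied to $G_1G_2e^H$, this gives
\begin{equation}\label{eq:ibp}
\E_\mu\big[G_1(L_iG_2+G_2L_iH)\big]=-\E_\mu\big[(L_iG_1)G_2\big].
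\end{equation}

The fields $L_i$ commute with each other and annihilate every $\bar z_q$. For a function $f$ of $y$ alone, $L_if=\bar z_p\partial_if$. Direct differentiation of~\eqref{eq:H} yields
\begin{align}
L_iH&=\bar z_p\partial_iV-y_{p\alpha}\Big(h_p+\sum_lJ_{pl}\bar z_l\Big),\label{eq:LH}\\
L_jL_iH&=\bar z_p\bar z_q\,\partial_i\partial_jV-\mathbf 1_{i=j}\,\bar z_p\Big(h_p+\sum_lJ_{pl}\bar z_l\Big).\nonumber
\end{align}
Thus $S$ is the conditional mean of the second variation of $-H$:
\begin{equation}\label{eq:Sishess}
S_{ij}=-\cond{L_iL_jH}.
\end{equation}

For a real polynomial $u(y)$, put $u_i=\partial_iu$ and define
\[
\Psi_u=\sum_i\big(L_iu_i+u_iL_iH\big),\qquad\calA u=\cond{\Psi_u}.
\]
The function $\calA u$ is real. By~\eqref{eq:ibp}, every smooth $f(y)$ satisfies
\begin{equation}\label{eq:form}
\E_\nu[f\,\calA u]=-\E_\nu\sum_pm_p\nabla_pf\cdot\nabla_pu.
\end{equation}
So $\calA$ generates a diffusion on $B^n$ which is reversible for $\nu$.

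The next identity concerns the square of $\Psi_u$, not its squared modulus.

\begin{lemma}\label{lem:bochner}
For every real polynomial $u(y)$,
\[
\E_\mu[\Psi_u^2]=\E_\nu\sum_{p,q}M_{pq}\|\nabla^2_{pq}u\|_{\mathrm F}^2+\E_\nu[\nabla u^\top S\nabla u].
\]
\end{lemma}
\begin{proof}
By~\eqref{eq:ibp}, $\E_\mu[\Psi_u^2]=-\sum_i\E_\mu[u_iL_i\Psi_u]$. Since the fields commute,
\[
L_i\Psi_u=\sum_j\Big(L_j(L_iu_j)+(L_iu_j)L_jH\Big)+\sum_ju_jL_iL_jH.
\]
Apply~\eqref{eq:ibp} to the first sum, with $G_1=u_i$ and $G_2=L_iu_j$. We obtain
\[
\E_\mu[\Psi_u^2]=\sum_{i,j}\E_\mu\big[(L_ju_i)(L_iu_j)\big]-\sum_{i,j}\E_\mu\big[u_iu_jL_iL_jH\big].
\]
Here $(L_ju_i)(L_iu_j)=\bar z_p\bar z_q(\partial_i\partial_ju)^2$. Condition on $y$ and use~\eqref{eq:Sishess}.
\end{proof}

We must now pass from $\Psi_u$ to its conditional mean. This is where the rotor inequality enters.

\begin{lemma}\label{lem:key}
For every real polynomial $u(y)$, $\ \E_\nu[(\calA u)^2]\ge\E_\nu[\nabla u^\top S\nabla u]$.
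\end{lemma}
\begin{proof}
By~\eqref{eq:LH}, $\Psi_u=c_0(y)+\sum_pc_p(y)\bar z_p$ with real coefficients. No $z_p$ appears. The quantity $\cond{\Psi_u^2}-\cond{\Psi_u}^2$ does not depend on $c_0$, and it is nonpositive by Lemma~\ref{lem:lorentz}. Hence $\E_\nu[(\calA u)^2]\ge\E_\mu[\Psi_u^2]$. Conclude with Lemma~\ref{lem:bochner} and $M_{pq}\ge0$.
\end{proof}

For a real vector field, Jensen's inequality would give $\cond{\Psi}^2\le\cond{\Psi^2}$, which goes the wrong way. The imaginary part of $L_i$ reverses the inequality.

One technical fact remains. It is proved in Appendix~\ref{app:density}.

\begin{lemma}\label{lem:density}
If all $h_p$ are positive, the functions $\calA u$, with $u$ a polynomial, are dense among the functions of mean zero in $L^2(\nu)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
In the interior of $B^n$, which has full measure, all $m_p$ are positive by Lemma~\ref{lem:currents}(b). There, Lemma~\ref{lem:S} shows that $S$ is invertible and gives the second inequality of~\eqref{eq:BL}.

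Let $Q$ be the middle term of~\eqref{eq:BL}, and assume $\E_\nu f=0$. For a polynomial $u$, use~\eqref{eq:form}, Cauchy--Schwarz and Lemma~\ref{lem:key} in turn:
\[
-\E_\nu[f\,\calA u]=\E_\nu[(m\nabla f)\cdot\nabla u]\le Q^{1/2}\big(\E_\nu[\nabla u^\top S\nabla u]\big)^{1/2}\le Q^{1/2}\|\calA u\|_{L^2(\nu)}.
\]
By Lemma~\ref{lem:density}, we may let $\calA u$ tend to $-f$. This gives $\E_\nu f^2\le Q$. The last statement of the theorem follows from $m_p\le1$.
\end{proof}

By approximation, the last statement also holds for Lipschitz functions $f$.

\begin{remark}\label{rem:sharp}
Let $V=\sum_{p<q}J_{pq}y_p\cdot y_q$ and $u=\sum_py_{p1}$. The coupling terms of~\eqref{eq:LH} cancel in the sum over $p$, so $\calA u=-f$ with $f=\sum_ph_py_{p1}$. Then~\eqref{eq:form} gives $\E_\nu f=0$ and $\Var_\nu f=\sum_ph_p\E_\nu m_p$. This equals the right-hand side of~\eqref{eq:BL}.
\end{remark}

\section{The sampling method}\label{sec:algo}

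The method runs a random walk on $y$ alone. The phases are integrated out using permanents, and are drawn only at the end. We rely on two known algorithms.

First, the permanent of a nonnegative rational matrix admits an FPRAS~\cite{JSV}. Combined with Lemma~\ref{lem:permanent}, it approximates $\rho(y)$ within $e^{\pm\xi}$, with failure probability at most $\xi$, in time polynomial in $n$, $\Lambda$, $1/\xi$ and the input size. Rounding $\kappa(y)$ to a symmetric rational matrix is harmless: $\log F$ changes by at most the sum of the entrywise errors.

Second, by~\cite[Thm.\,A.1]{Miao}, the zero-field rotor model with nonnegative couplings can be sampled within total variation $\xi$. The time is polynomial in the size of the graph, the sum of the couplings and $1/\xi$. Applying this with the extra site $0$, and subtracting $\theta_0$ from all phases, samples the phases given $y$.

To make the fields positive, set $\eta=\varepsilon/(20n)$ and
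\[
H_t=tH+\eta\sum_p\Re z_p,\qquad t\in[0,1].
\]
Each $H_t$ has the form~\eqref{eq:H} and satisfies~\eqref{eq:D}. Let $Z_t$, $\mu_t$, $\nu_t$ and $\rho_t$ be the corresponding objects. By Theorem~\ref{thm:poincare}, $\nu_t$ has Poincar\'e constant at most $1/\eta$. Moreover,
\begin{equation}\label{eq:ends}
Z_0=e^{\pm\varepsilon/20},\qquad Z_1=Ze^{\pm\varepsilon/20},\qquad d\mu_1/d\mu=e^{\pm\varepsilon/10}.
\end{equation}

It is convenient to replace balls by cubes. For $v\in[-1,1]^k$, define
\[
\psi(v)=\big(1+|v|^2-|v|_\infty^2\big)^{1/2},\qquad\Phi(v)=v/\psi(v).
\]
With $d=nk$, define on $[-1,1]^d$
\[
\sigma_t(v_1,\dots,v_n)=\rho_t\big(\Phi(v_1),\dots,\Phi(v_n)\big)\prod_p\psi(v_p)^{-N}.
\]

\begin{lemma}\label{lem:cube}
We have $\int\sigma_t=\mathrm{vol}(B)^nZ_t$. Applying $\Phi$ at each site maps the probability measure proportional to $\sigma_t$ to $\nu_t$. That measure has Poincar\'e constant at most $C=4k^3/\eta$, and $\log\sigma_t$ is Lipschitz with constant $\Gamma=12\Lambda^2+N\sqrt n$.
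\end{lemma}
\begin{proof}
The function $\phi(v)=|v|^2-|v|_\infty^2$ is homogeneous of degree two, and $|\nabla\phi(v)|\le2|v|$ almost everywhere. Also, $|\Phi(v)|\le1$ exactly when $|v|_\infty\le1$. So $\Phi$ maps the cube onto $B$, with inverse $y\mapsto y/\sqrt{1-\phi(y)}$. On $B$ we have $1-\phi\ge1/k$.

Differentiating, $\Phi$ is $2$-Lipschitz, its inverse is $2k^{3/2}$-Lipschitz, and $\log\psi$ is $1$-Lipschitz. By Euler's identity, the Jacobian of $\Phi$ is $\psi^{-k}(1-\phi/\psi^2)=\psi^{-N}$. Finally, Lemma~\ref{lem:currents}(c) gives $|\nabla\log\rho_t|\le\Lambda+\frac12(2\Lambda+1)^2\le6\Lambda^2$. All claims follow by a change of variables.
\end{proof}

Choose the largest $\delta$ such that $2/\delta$ is an integer and $\Gamma\sqrt d\,\delta\le\varepsilon/20$. Cut $[-1,1]^d$ into cells of side $\delta$, and let $\calG$ be the set of their centers. Let $\pi_t$ be the distribution on $\calG$ proportional to $\sigma_t$. Algorithm~\ref{algo} uses the lazy Metropolis walk for $\pi_1$. The walk for $\pi_t$ is defined in the same way.

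\begin{algorithm}[h]
\caption{Sampling dominated vector spins}\label{algo}
\begin{algorithmic}[1]
\State \textbf{Input:} $J$, $h$, $V$, $\Lambda$, $\varepsilon$
\State Start at any $a\in\calG$
\For{the number of steps given by Lemma~\ref{lem:walk} with $\xi=\varepsilon/10$}
\State With probability $1/2$, skip this step
\State Pick $b$ uniformly among the $2d$ points $a\pm\delta e_i$
\State If $b\in\calG$, set $a\gets b$ with probability $\min(1,\sigma_1(b)/\sigma_1(a))$
\EndFor
\State Draw $v$ uniformly in the cell of $a$, and set $y_p=\Phi(v_p)$ for all $p$
\State Draw the phases from $\mu_1$ given $y$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:walk}
From any starting point, the walk for $\pi_t$ is within total variation $\xi$ of $\pi_t$ after
\[
\Big\lceil100\,dC\delta^{-2}\Big(d\log(2/\delta)+2\Gamma\sqrt d+\log(1/\xi)\Big)\Big\rceil
\]
steps.
\end{lemma}
\begin{proof}
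By Lemma~\ref{lem:cube} and Lemma~\ref{lem:grid} in Appendix~\ref{app:grid}, the spectral gap is at least $\delta^2/(100\,dC)$. Every point of $\calG$ has mass at least $(\delta/2)^de^{-2\Gamma\sqrt d}$. Apply the usual bound for lazy reversible chains~\cite[Thm.\,12.4]{LP}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algo}]
First suppose $\sigma_t$ can be evaluated exactly.

For (b), run Algorithm~\ref{algo}. There are four sources of error in total variation: the walk, the replacement of $\sigma_1$ by a function constant on cells, the sampling of the phases, and the replacement of $\mu$ by $\mu_1$. Each is at most $\varepsilon/10$. For the second, use that $\sigma_1$ differs on each cell from its central value by a factor $e^{\pm\varepsilon/20}$. For the last, use~\eqref{eq:ends}.

For (a), let $Y_t=\delta^d\sum_{a\in\calG}\sigma_t(a)$. Then $Y_t=\mathrm{vol}(B)^nZ_te^{\pm\varepsilon/20}$, so~\eqref{eq:ends} gives $Y_1/Y_0=Ze^{\pm\varepsilon/5}$. With $T=\lceil\Lambda\rceil$, write
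\[
\frac{Y_1}{Y_0}=\prod_{b=0}^{T-1}\E_{\pi_{b/T}}\bigg[\frac{\sigma_{(b+1)/T}}{\sigma_{b/T}}\bigg].
\]
Since $|H|\le\Lambda$, each ratio under an expectation lies in $[1/e,e]$. By Hoeffding's inequality, $O(T^2\varepsilon^{-2}\log(2T))$ independent samples per factor estimate all factors within $e^{\pm\varepsilon/(10T)}$, with probability at least $7/8$. Produce each sample by a separate run of the walk. Take $\xi$ in Lemma~\ref{lem:walk} so small that the total variation errors add up to at most $1/16$.

Now replace each evaluation of $\sigma_t$ by a fresh estimate within $e^{\pm\xi'}$, with failure probability $\xi'$. This changes the law of one step by $O(\xi')$ in total variation. It changes the product above by a factor $e^{\pm2T\xi'}$. The total number of steps is polynomial, so an inverse polynomial $\xi'$ suffices. In (b), it adds at most $\varepsilon/10$ to the error. In (a), it adds at most $1/16$ to the failure probability, and the output is $Ze^{\pm\varepsilon/2}$.
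\end{proof}

\section{About necessity of the domination condition}\label{sec:hard}

If domination fails even slightly, two strongly coupled spins can be made to prefer the two poles of a transverse axis. They then act as one Ising spin.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
We reduce from Max-Cut. Take a simple graph with $n_0$ vertices and edge set $E$, and let $c^*$ be the size of its maximum cut. Create two sites $p,p'$ for each vertex $p$, so that $n=2n_0$. With $W=\lceil n_0/\lambda\rceil$, define
\[
G(x)=W\sum_p\Big(\Re(z_p\bar z_{p'})+(1+\lambda)y_{p1}y_{p'1}\Big)+\sum_{pq\in E}\Big(\Re(z_p\bar z_q)-y_{p1}y_{q1}\Big).
\]
For every $\beta>0$, $H=\beta G$ has the form~\eqref{eq:H} and satisfies the relaxed condition. Using $2ab\le a^2+b^2$ and $y_{p1}^2\le1-|z_p|^2$,
\begin{align*}
\Re(z_p\bar z_{p'})+(1+\lambda)y_{p1}y_{p'1}&\le1+\lambda-\frac\lambda2|z_p|^2,\\
\sum_{pq\in E}\Re(z_p\bar z_q)&\le\frac{n_0}2\sum_p|z_p|^2.
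\end{align*}
Since $W\lambda\ge n_0$, it follows that $G\le Wn_0(1+\lambda)-\sum_{pq\in E}y_{p1}y_{q1}$. The right-hand side is multilinear, so it is maximized at signs. Equality holds when $y_{p1}=y_{p'1}=\pm1$ for all $p$. Therefore,
\[
\max G=Wn_0(1+\lambda)+2c^*-|E|.
\]

Take $\beta=n^2$. The Lipschitz constant of $H$ is polynomial in $n$. So $H\ge\max H-1$ on a product of spherical caps of inverse polynomial radius, and
\[
\beta\max G-O(n\log n)\le\log Z\le\beta\max G.
\]
For large $n$, an approximation of $Z$ within a factor of $2$ determines the integer $c^*$.
\end{proof}

\section{Perspectives and conclusions}

Two dominating ferromagnetic coordinates make a vector spin system tractable at every temperature, whatever the frustration in the other coordinates. The matrix which certifies concavity at zero temperature continues to control variances at positive temperature, once it is averaged over the phases and computed along complex rotations.

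We do not know whether one dominating coordinate suffices, as it does for the Lee--Yang theorem~\cite{Sun}. The signs of that coordinate would form an Ising model, for which we have no substitute for Lemma~\ref{lem:lorentz}.

Theorem~\ref{thm:poincare} concerns functions of $y$ only. It does not imply that Langevin dynamics on all $N$ coordinates mixes rapidly, because the rotor model given $y$ can have metastable twisted states. Whether that dynamics has a polynomial relaxation time for every isotropic ferromagnet with $N\ge3$ is a question we leave open.

Finally, our running time is polynomial in the size of the couplings rather than in their bit length, and its exponent is large. A joint walk on $y$ and the currents would avoid the permanents, and might benefit from the fact that the constant in Theorem~\ref{thm:poincare} does not grow with $n$.

\appendix

\section{Density of the range}\label{app:density}

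The operator $\calA$ degenerates on the boundary of $B^n$. We therefore lift it to $\calM$, which has no boundary. We use H\"ormander's theorem~\cite[Thm.\,1.1]{Hor}. Suppose smooth real vector fields $Y_1,Y_2,\dots$ and their iterated brackets span every tangent space. Then, for any smooth real vector field $Y_0$, every distributional solution of $(\sum_{b\ge1}Y_b^2+Y_0)g=0$ is smooth.

\begin{proof}[Proof of Lemma~\ref{lem:density}]
By~\eqref{eq:form}, each $\calA u$ has mean zero. It suffices to show that any $g\in L^2(\nu)$ orthogonal to all $\calA u$ is constant.

Let $\bar\mu=Z^{-1}\rho(y)\,dx$. This measure on $\calM$ has $y$-marginal $\nu$, and a smooth positive density. With $\gamma_p$ from Lemma~\ref{lem:currents}(b) and the fields~\eqref{eq:X}, define
\[
\calP G=\frac1\rho\sum_{i=(p,\alpha)}\ \sum_{b=1}^2X_i^b\big(\rho\,\gamma_p\,X_i^bG\big).
\]
For smooth $G_1,G_2$ on $\calM$,
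\begin{equation}\label{eq:lift}
\E_{\bar\mu}[G_1\calP G_2]=-\E_{\bar\mu}\sum_{i,b}\gamma_p\,(X_i^bG_1)(X_i^bG_2).
\end{equation}

A phase rotation $z_p\mapsto e^{\ii\theta}z_p$ rotates the pair $(X_i^1,X_i^2)$ and fixes $\rho$ and all $\gamma_q$. Hence $\calP$ commutes with phase rotations, and it maps functions of $y$ to functions of $y$. For such functions,
\[
\gamma_p\sum_b(X_i^bf)(X_i^bu)=\gamma_pr_p^2\,\partial_if\,\partial_iu=m_p\,\partial_if\,\partial_iu.
\]
Comparing~\eqref{eq:lift} with~\eqref{eq:form} shows that $\calP u=\calA u$.

Let $G$ be a polynomial in all the coordinates. Its average over the phases is a polynomial in $y$ and the $|z_p|^2$. On $\calM$, that average equals a polynomial $u(y)$. Since $g$ depends on $y$ only,
\[
\E_{\bar\mu}[g\,\calP G]=\E_{\bar\mu}[g\,\calP u]=\E_\nu[g\,\calA u]=0.
\]
Polynomials are dense in $C^2(\calM)$, and $\calP$ is symmetric by~\eqref{eq:lift}. Thus $\calP g=0$ in the sense of distributions.

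The operator $\calP$ is the sum of squares of the fields $\sqrt{\gamma_p}X_i^b$, plus a smooth vector field. The $X_i^b$ and their brackets include the rotations in all coordinate planes of each sphere, so they span every tangent space. Multiplying the fields by smooth positive functions preserves this property. By H\"ormander's theorem, $g$ is smooth on $\calM$.

Now~\eqref{eq:lift} with $G_1=G_2=g$ shows that every $X_i^b$ annihilates $g$. So do their brackets. As $\calM$ is connected, $g$ is constant.
\end{proof}

\section{Technical discretization lemma}\label{app:grid}

\begin{lemma}\label{lem:grid}
Let $\sigma>0$ on $[-1,1]^d$, with $\log\sigma$ Lipschitz of constant $\Gamma$. Suppose the probability measure proportional to $\sigma$ has Poincar\'e constant at most $C$, where $C\ge1$. Let $\delta\le1$, with $2/\delta$ an integer and $\Gamma\sqrt d\,\delta\le1/2$. Then the lazy Metropolis walk on $\calG$ for $\pi\propto\sigma$ has spectral gap at least $\delta^2/(100\,dC)$.
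\end{lemma}
\begin{proof}
The Dirichlet form of the walk is a sum over the edges of the grid:
\[
\mathcal E(f)=\frac1{4d}\sum_{\{a,b\}}\min\big(\pi(a),\pi(b)\big)\big(f(a)-f(b)\big)^2.
\]

Draw $U$ with density proportional to $\sigma$. Round its coordinates independently to get $U'\in\calG$, as follows. If $U_i$ lies between two consecutive grid values, choose one of them at random with mean $U_i$. Otherwise, choose the nearest grid value.

For each $a\in\calG$, the function $v\mapsto\Pr(U'=a\mid U=v)$ has integral $\delta^d$. It is supported where $|v-a|_\infty\le\delta$, and there $\sigma(v)=\sigma(a)e^{\pm1/2}$. After normalization, this gives $\Pr(U'=a)=\pi(a)e^{\pm1}$. In particular, $\Var_\pi f\le e\Var f(U')$.

Consider the edge through $U'$ in direction $i$ whose endpoints have $i$th coordinates on either side of $U_i$. Let $\Delta_i$ be the increment of $f$ along it, with $\Delta_i=0$ if there is no such edge. The Efron--Stein inequality gives
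\[
\Var\big(f(U')\mid U\big)\le\frac14\sum_i\E[\Delta_i^2\mid U].
\]
The function $\tilde f(U)=\E[f(U')\mid U]$ is Lipschitz, with $\partial_i\tilde f=\delta^{-1}\E[\Delta_i\mid U]$ almost everywhere. The law of total variance and the Poincar\'e inequality for $\tilde f$ then yield
\[
\Var f(U')\le\Big(\frac14+\frac C{\delta^2}\Big)\sum_i\E\Delta_i^2.
\]

An edge $\{a,b\}$ is used only if $U'\in\{a,b\}$. This has probability at most $e(1+\sqrt e)\min(\pi(a),\pi(b))$. Altogether,
\[
\Var_\pi f\le e^2(1+\sqrt e)\cdot\frac{5C}{4\delta^2}\cdot4d\,\mathcal E(f)\le\frac{100\,dC}{\delta^2}\,\mathcal E(f).\qedhere
\]
\end{proof}

\end{document}
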